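\documentclass[12pt]{amsart}
\usepackage{times,fullpage}
\usepackage{latexsym,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\db}{\bar\partial}
\newcommand{\ltb}{b_1^{(2)}}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title{The Novikov--Shubin invariants of K\"ahler groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Extending Gromov's theorem on K\"ahler groups with positive first $\ell^2$-Betti number, we classify the non-amenable K\"ahler groups whose second Novikov--Shubin invariant is finite. More generally, we prove a theorem of Siu--Beauville type for all non-amenable target groups for which this invariant is finite. We deduce a spectral gap for K\"ahler groups with rapid decay, and a factorization theorem for homomorphisms from K\"ahler groups onto one-relator groups and free-by-cyclic groups.
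\end{abstract}

\maketitle

\hfill {\small {\it There is a tremendous gap between few computed}}

\hfill {\small {\it examples and few general theorems.}\footnote{A.~Reznikov~\cite[Introduction]{Rez}}}

\bigskip

\section{Introduction}

Let $G$ be a finitely presented group, and $\Delta_1$ the Laplacian on the square-summable one-cochains of its Cayley complex. Let $N_G(\lambda)$ be the von Neumann dimension of the spectral subspace of $\Delta_1$ for the interval $[0,\lambda]$. The value $N_G(0)$ is the first $\ell^2$-Betti number $\ltb(G)$, and the behavior near zero is measured by
$$
a(G)=\sup\{a\geq 0 \ \vert \ N_G(\lambda)=O(\lambda^{a/2}) \text{ as } \lambda\to 0\}\in[0,\infty] \ .
$$
If $\ltb(G)>0$, for example if $G$ has deficiency at least two, then $a(G)=0$. For all other non-amenable groups $a(G)$ is the second Novikov--Shubin invariant. It is finite for many groups whose $\ell^2$-Betti numbers all vanish. For instance, it equals $1$ for closed hyperbolic three-manifold groups and $2/3$ for cocompact lattices in $\widetilde{SL}_2(\R)$, see~\cite{LL}.

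By a \emph{pencil} on a compact K\"ahler manifold $X$ we mean a surjective holomorphic map with connected fibers $p\colon X\longrightarrow\Sigma$ onto a curve. It induces a surjection from $\pi_1(X)$ to an orbifold group $\pi_1^{orb}(\Sigma)$. The use of $\ell^2$-invariants in the theory of K\"ahler groups rests on the following result:

\begin{thm}{\rm (Gromov~\cite{G}, Arapura--Bressler--Ramachandran~\cite{ABR})}\label{t:gromov}
If $\ltb(\pi_1(X))>0$, then $X$ has a pencil for which $\pi_1(X)\longrightarrow\pi_1^{orb}(\Sigma)$ has finite kernel.
\end{thm}

Kotschick~\cite{Kot} used the first $\ell^2$-Betti number to classify the K\"ahler groups of deficiency at least two, sharpening the theorem of Green--Lazarsfeld~\cite{GL2} and Gromov. These arguments give no information when $\ltb$ vanishes, however much spectrum there is near zero. We show that a polynomial amount of such spectrum is already enough to produce a pencil.

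\begin{thm}\label{t:main}
Let $\Gamma$ be the fundamental group of a compact K\"ahler manifold $X$, and assume that $\Gamma$ is not amenable. Then $a(\Gamma)<\infty$ if and only if $X$ has a pencil inducing an exact sequence
\begin{equation}\label{eq:ext}
1\longrightarrow K\longrightarrow\Gamma\longrightarrow\pi_1^{orb}(\Sigma)\longrightarrow 1
\end{equation}
with $K$ finitely generated and virtually nilpotent.
\end{thm}

The orbifold in~\eqref{eq:ext} is necessarily hyperbolic. Theorem~\ref{t:gromov} is a special case, because an infinite amenable normal subgroup forces $\ltb=0$. Theorem~\ref{t:main} is also a counterpart for one-forms of the theorem of Gromov and Varopoulos that the heat kernel on functions decays faster than every power unless the group is virtually nilpotent. As the three-manifold groups show, no such statement holds for one-forms without the K\"ahler assumption.

The proof applies to quotients of K\"ahler groups. Given a surjection $\varphi\colon\pi_1(X)\longrightarrow G$ and a pencil $p$, we call the image in $G$ of the fundamental group of a regular fiber the \emph{fiber group} of $p$. It is a normal subgroup, and modulo this subgroup $\varphi$ factors through $\pi_1^{orb}(\Sigma)$. The Siu--Beauville theorem, cf.~\cite[Ch.~2]{ABCKT}, says that for a surface group $G$ of genus at least two there is a pencil with trivial fiber group.

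\begin{thm}\label{t:SB}
Let $G$ be a finitely presented non-amenable group with $a(G)<\infty$. For every compact K\"ahler manifold $X$ and every surjection $\pi_1(X)\longrightarrow G$ there is a pencil on $X$ whose fiber group is virtually nilpotent.
\end{thm}

No geometric hypothesis is imposed on $G$. A first application concerns Gromov's spectral gap for K\"ahler hyperbolic manifolds~\cite{G2}. In degree one we obtain such a gap without any assumption on the K\"ahler class.

\begin{cor}\label{c:gap}
Let $\Gamma=\pi_1(X)$ be a non-amenable K\"ahler group which is not of the form~\eqref{eq:ext} with $K$ virtually nilpotent.
\begin{enumerate}
\item A harmonic function on a Cayley graph of $\Gamma$ is constant if its energy on balls grows at most polynomially.
\item If $\Gamma$ has the rapid decay property, then $H^1(\Gamma;\pi)=0$ for every tempered representation $\pi$, and zero is not in the spectrum of the Laplacian on one-forms of the universal covering of $X$.
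\end{enumerate}
\end{cor}

A second application concerns groups with few relations. For target groups of deficiency at least two, Gromov's method gives a pencil with finite fiber group. For coherent groups we can lower the deficiency to one.

\begin{thm}\label{t:few}
Let $G$ be a non-amenable coherent group of positive deficiency. For every compact K\"ahler manifold $X$ and every surjection $\pi_1(X)\longrightarrow G$ there is a pencil on $X$ whose fiber group is finite or infinite cyclic.
\end{thm}

This applies to all non-amenable one-relator groups~\cite{JL}, and to all groups $\F_r\rtimes\Z$ with $\F_r$ free of rank $r\geq 2$~\cite{FH}. Among these, the cubulated hyperbolic ones are already covered by the work of Delzant--Gromov~\cite{DG} and Delzant--Py~\cite{DP2}. Products of curves mapping onto $\F_2\times\Z$ and onto $\F_2\times\F_2$ show that infinite cyclic fiber groups cannot be avoided, and that the conclusion can fail in deficiency zero.

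The proof of Theorem~\ref{t:SB} has no square-integrable holomorphic form to start from. Instead, the spectrum near zero yields a pluriharmonic map $F$ to a Hilbert space. If $\partial F$ has rank one, we obtain a pencil. Otherwise, we compare two estimates for the effect of wedging the heat kernel with $\partial F$. A lower bound comes from commuting the heat operator with $F$, in the spirit of generic vanishing~\cite{GL1}. An upper bound comes from a Hodge index inequality for forms with values in Hilbert--Schmidt operators. The two bounds are compatible only if the heat trace decays faster than every power.

Section~\ref{s:back} contains the analytic background, and Section~\ref{s:pencil} the results about pencils. The Hodge index inequality is proved in Section~\ref{s:hodge}. In Section~\ref{s:main} we estimate the heat trace and prove Theorems~\ref{t:main} and~\ref{t:SB} and Corollary~\ref{c:gap}. Theorem~\ref{t:few} is proved in Section~\ref{s:few}.

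\section{Background on spectral density and unitary coefficients}\label{s:back}

Throughout, $(X,\omega)$ is a compact connected K\"ahler manifold of complex dimension $n$, and $G$ is a finitely presented non-amenable quotient of $\pi_1(X)$. We write $M\longrightarrow X$ for the corresponding covering, and $D\subset M$ for a bounded fundamental domain. The letters $c$ and $C$ denote positive constants which may change from line to line.

We refer to~\cite[Ch.~1--2]{Lueck} for von Neumann traces and spectral density functions. The trace $\Tr A$ of a $G$-equivariant smoothing operator on $M$ is the integral over $D$ of the pointwise trace of its kernel, and $\Vert A\Vert_2^2=\Tr A^*A$. Let
$$
\Box=\partial\partial^*+\partial^*\partial=\db\db^*+\db^*\db \ , \qquad P_t=e^{-t\Box} \ .
$$
On forms of type $(p,0)$ we have $\langle\Box\alpha,\alpha\rangle=\Vert\db\alpha\Vert^2$. Let $V(\lambda)$ be the spectral subspace of $\Box$ on $(1,0)$-forms for the interval $[0,\lambda]$, and put
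$$
N(\lambda)=\dim_G V(\lambda) \ , \qquad Z(t)=\int e^{-t\lambda}\,dN(\lambda) \ .
$$
Thus $Z(t)$ is the trace of $P_t$ on $(1,0)$-forms.

\begin{lem}\label{l:compare}
If $a(G)<\infty$, then there is a $k$ for which $N(\lambda)$ is not $O(\lambda^k)$ as $\lambda\to0$, and $Z(t)$ is not $O(t^{-k})$ as $t\to\infty$.
\end{lem}
\begin{proof}
Up to rescaling the variable, the spectral density near zero is a homotopy invariant, and it is the same for forms and for cochains~\cite[Ch.~2]{Lueck}. Attaching finitely many two-cells to $X$ gives a complex with fundamental group $G$, and can only increase the Laplacian on one-cochains. Since the $(0,1)$-forms are conjugate to the $(1,0)$-forms, $2N(C\lambda)\geq N_G(\lambda)$ for small $\lambda$. Finally, $Z(t)\geq e^{-1}N(1/t)$.
\end{proof}

\begin{lem}\label{l:uc}
Let $\hat U\subset M$ be the preimage of a non-empty open subset of $X$. Then all $(1,0)$-forms $\alpha$ with $\alpha,\db\alpha\in L^2$ satisfy
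$\Vert\alpha\Vert^2\leq C\,(\Vert\alpha\Vert_{\hat U}^2+\Vert\db\alpha\Vert^2)$.
\end{lem}
\begin{proof}
Choose connected open sets $D\subset\Omega'\Subset\Omega\Subset M$. For every $\varepsilon>0$ there is a $C_\varepsilon$ with
$$
\Vert\alpha\Vert^2_{\Omega'}\leq\varepsilon\Vert\alpha\Vert^2_{\Omega}+C_\varepsilon\,(\Vert\alpha\Vert^2_{\Omega\cap\hat U}+\Vert\db\alpha\Vert^2_\Omega) \ .
$$
Otherwise Rellich's lemma would produce a non-zero holomorphic form on $\Omega$ vanishing on an open set. Sum over the translates of $\Omega$, and take $\varepsilon$ small.
\end{proof}

An orthogonal or unitary representation $\pi$ is \emph{tempered} if it is weakly contained in the regular representation. Ultrapowers of the regular representation are tempered. Temperedness is preserved by restriction to subgroups and by tensor products with arbitrary unitary representations. A group is amenable if one of its tempered representations has almost invariant vectors; see~\cite[App.~F and G]{BHV}. We shall use two consequences repeatedly:
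\begin{itemize}
\item in a tempered representation, the stabilizer of a non-zero vector is amenable;
\item for a tempered representation of $G$, the Laplacian on sections of the associated flat Hilbert bundle over $X$ is invertible.
\end{itemize}
Local elliptic estimates and the K\"ahler identities hold for flat Hilbert bundles, as one sees componentwise in a parallel orthonormal frame.

The next lemma is an instance of a construction of Mok~\cite{Mok} and Korevaar--Schoen~\cite{KS}, which was also applied to K\"ahler groups by Reznikov~\cite{Rez}.

\begin{lem}\label{l:F}
Suppose zero is in the spectrum of $\Delta_1$. Then there are a tempered orthogonal representation $\pi$ of $G$ on a separable real Hilbert space $H$ with $H^1(G;\pi)\neq0$, and a non-constant smooth map $F\colon M\longrightarrow H$, such that $g^*dF=\pi(g)dF$ for all $g\in G$ and $\beta=\partial F$ is holomorphic.
\end{lem}
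\begin{proof}
Take real unit cochains $c_k$ with $\Delta_1c_k\to0$. They define a non-zero cocycle, orthogonal to all coboundaries, with values in an ultrapower of $\ell^2G$. Let $\pi$ be the subrepresentation generated by its values. The associated affine action has no fixed point. Choose a smooth map $F_0\colon M\longrightarrow H$ equivariant for this action. Then $\Delta F_0$ is a section of the flat bundle over $X$, and $F=F_0-\Delta^{-1}(\Delta F_0)$ is harmonic, equivariant, and therefore non-constant. The one-form $dF$ on $X$ is harmonic, so its $(1,0)$-part is holomorphic.
\end{proof}

We fix an orthonormal basis of $H$ and write $F_j$ and $\beta_j=\partial F_j$ for the components. All derivatives of $F$ are bounded. We say that $\beta$ has \emph{rank one} if $\beta_j\wedge\beta_k=0$ for all $j$ and $k$.

\section{Pencils and their fiber groups}\label{s:pencil}

For a pencil $p\colon X\longrightarrow\Sigma$ with regular fiber $\Phi$, the multiplicities of the fibers define an orbifold structure on $\Sigma$ for which
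$$
\pi_1(\Phi)\longrightarrow\pi_1(X)\longrightarrow\pi_1^{orb}(\Sigma)\longrightarrow1
$$
is exact, see Catanese~\cite{Cat}. Thus the fiber group $K\subset G$ is finitely generated and normal.

The first step in the next proof is a familiar factorization argument, compare~\cite{DP1}. The last step uses an idea of Carri\`ere and Ghys~\cite{CG}.

\begin{prop}\label{p:rankone}
If the form $\beta$ in Lemma~\ref{l:F} has rank one, then $X$ has a pencil with amenable fiber group.
\end{prop}
\begin{proof}
On the universal covering $\tilde X$ write $\beta=df$. The holomorphic map $f\colon\tilde X\longrightarrow H_\C$ is equivariant for an affine isometric action of $\pi_1(X)$ with linear part $\pi$. We may assume that the component $f_1$ is not constant.

Near a point $x$ write $f_1-f_1(x)=h^k$, where the germ $h$ is not a proper power. The non-zero local fibers of $h$ are smooth and connected~\cite{MM}, and $f$ is constant on them. Hence $f=\iota\circ h$ for a holomorphic germ $\iota\colon(\C,0)\longrightarrow H_\C$. Since $\iota(w)=\iota(w')$ implies $w^k=(w')^k$, we can make $\iota$ injective by replacing $h$ with a power. Let $S$ be the set of all germs of curves in $H_\C$ obtained in this way. The injective parametrizations are the charts of a complex structure on $S$, which is Hausdorff by the identity theorem. We have factored $f$ as
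$$
\tilde X\longrightarrow S\stackrel{\iota}{\longrightarrow}H_\C \ ,
$$
where $S$ is a connected Riemann surface. It is non-compact because $\iota$ is not constant. The group $\pi_1(X)$ acts on $S$, preserving the length metric induced by $\iota$. So the closure $\Lambda$ of its image in $\operatorname{Aut}(S)$ acts properly.

Suppose $\Lambda$ is discrete. The Stein factorization of $X\longrightarrow S/\Lambda$ is a pencil. The image of $\pi_1(\Phi)$ preserves every component of the preimage in $\tilde X$ of every regular fiber, and $f$ is constant on these components. Therefore the fiber group fixes all values of $\beta$, and so it is amenable.

Suppose $\Lambda$ is not discrete, and let $H_0\subset H_\C$ be the closed span of the values of $\beta$. The formula $\pi(\gamma)d\iota(v)=d\iota(\gamma_*v)$ shows that the action on $H_0$ extends to a continuous representation of $\Lambda$. The kernel of the action of $G$ on $H_0$ is amenable, so $\Lambda$ is not solvable. The disc is the only non-compact Riemann surface whose automorphism group is neither discrete nor solvable. It follows that $\Lambda=PSL_2(\R)$, and this simple group acts faithfully on $H_0$. The image of $\pi_1(X)$ in $\Lambda$ contains a dense free subgroup~\cite[Thm.~1.1]{BG}, and hence pairs of free generators arbitrarily close to the identity. So $G$ contains pairs $g,g'$ generating a free group of rank two which move a given unit vector of $H_0$ arbitrarily little. This is impossible, since temperedness gives Kesten's bound $\Vert\pi(g+g^{-1}+g'+g'^{-1})\Vert\leq2\sqrt3$.
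\end{proof}

\begin{prop}\label{p:fiber}
Let $K$ be the fiber group of a pencil, and assume that $G/K$ is not amenable. If $K$ is not virtually nilpotent, then $N(\lambda)=O(\lambda^k)$ for all $k$.
\end{prop}
\begin{proof}
As $K$ is non-trivial, $n\geq2$. The pencil lifts to an equivariant map $\hat p\colon M\longrightarrow\hat\Sigma$ to a Riemann surface on which $G/K$ acts properly and cocompactly. By non-amenability, $\hat\Sigma$ satisfies a linear isoperimetric inequality, so an invariant area form $\nu$ has a bounded primitive~\cite{Sik}. For $\alpha\in V(\lambda)$, with $\lambda\leq1$, Stokes's theorem gives
\begin{equation}\label{eq:vert}
\int_M i\alpha\wedge\bar\alpha\wedge\hat p^*\nu\wedge\omega^{n-2}\leq C\Vert\alpha\Vert\,\Vert d\alpha\Vert\leq C\lambda^{1/2}\Vert\alpha\Vert^2 \ .
\end{equation}

Let $B\Subset B'\subset\Sigma$ be small discs of regular values, with coordinate $z$. Over $B'$ write $\alpha=h\,dz+\alpha'$, with $\alpha'$ pointwise orthogonal to $dz$. By~\eqref{eq:vert}, $\Vert\alpha'\Vert\leq C\lambda^{1/4}\Vert\alpha\Vert$. Each Sobolev norm is bounded on $V(1)$ by a multiple of the $L^2$-norm, so interpolation gives $\Vert d\alpha'\Vert\leq C\lambda^{1/8}\Vert\alpha\Vert$ over $B$.

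Identify the preimage of $B$ in $M$ smoothly and equivariantly with $B\times\hat\Phi$, where $\hat\Phi$ is the preimage of $\Phi$. Let $h_z$ be the restriction of $h$ to $\{z\}\times\hat\Phi$. From $d\alpha=dh\wedge dz+d\alpha'$ and from Lemma~\ref{l:uc} we obtain, for small $\lambda$,
$$
\int_B\Vert dh_z\Vert^2\leq C\lambda^{1/4}\Vert\alpha\Vert^2 \ , \qquad \int_B\Vert h_z\Vert^2\geq c\Vert\alpha\Vert^2 \ .
$$
Let $\Pi$ be the spectral projection for $[0,\lambda^{1/8}]$ of the Laplacian on functions on $\hat\Phi$. It follows that $\int_B\Vert\Pi h_z\Vert^2\geq c\Vert\alpha\Vert^2$ for small $\lambda$. The equivariant maps $r_z\colon V(\lambda)\longrightarrow L^2(\hat\Phi)$ sending $\alpha$ to $h_z$ are uniformly bounded, by the Sobolev trace theorem. Hence
$$
c\,N(\lambda)\leq\int_B\Tr(r_z^*\Pi r_z)\leq C\Tr\Pi \ .
$$
Now $\Tr\Pi$ is the spectral density at $\lambda^{1/8}$ for functions on the connected $K$-covering of $\Phi$. By the theorems of Gromov and Varopoulos~\cite[Thm.~2.55]{Lueck}, it decays faster than every power.
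\end{proof}

\section{A Hodge index inequality}\label{s:hodge}

The cup product lemmas of Gromov~\cite{G} and Delzant--Gromov~\cite{DG} show that certain holomorphic one-forms on open K\"ahler manifolds have vanishing wedge product. We need a quantitative version in which one form is only approximately closed and the other is not square-integrable.

Assume $n\geq2$, and let $\beta$ be as in Lemma~\ref{l:F}. For $\xi\in H_\C$ let $\beta^\xi=\sum_j\bar\xi_j\beta_j$. This is a bounded holomorphic one-form on $M$. We use the Sobolev norm $\Vert\alpha\Vert_*^2=\langle(1+\Box)^{n+1}\alpha,\alpha\rangle$, for which
\begin{equation}\label{eq:sob}
\sum_{g\in G}\sup_{gD}\vert\alpha\vert^2\leq C\Vert\alpha\Vert_*^2 \ .
\end{equation}

\begin{prop}\label{p:hodge}
For all $\xi\in H_\C$ and all $(1,0)$-forms $\alpha$ on $M$ with $\Vert\alpha\Vert_*<\infty$,
$$
\Vert\beta^\xi\wedge\alpha\Vert^2\leq C\,\vert\xi\vert^2\,\Vert\alpha\Vert_*^{3/2}\,\Vert d\alpha\Vert^{1/2} \ .
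$$
\end{prop}
\begin{proof}
We may assume $\vert\xi\vert=1$. Let $\sigma$ be the representation of $G$ by conjugation on the real Hilbert space of Hermitian Hilbert--Schmidt operators on $H_\C$. Its complexification is $\pi\otimes\bar\pi$, so it is tempered. For real $(1,1)$-forms on $X$ with coefficients in $\sigma$ put
$$
q(\tau,\tau')=\int_X\langle\tau\wedge\tau'\rangle\wedge\omega^{n-2} \ .
$$
One such form is $\Theta=(i\beta_j\wedge\bar\beta_k)_{j,k}$. With $A$ the orthogonal projection onto $\C\xi$, another one is
$$
\tau=\sum_{g\in G}(g^{-1})^*(i\alpha\wedge\bar\alpha)\otimes\sigma(g)A \ .
$$
By~\eqref{eq:sob} and the Cauchy--Schwarz inequality, the sum and its first derivatives converge in $L^2(D)$, and
\begin{equation}\label{eq:tau}
\Vert\tau\Vert\leq C\Vert\alpha\Vert_*^2 \ , \qquad \Vert d\tau\Vert\leq C\Vert\alpha\Vert_*\Vert d\alpha\Vert \ .
\end{equation}

For $(1,0)$-forms $\alpha$ and $\alpha'$, the form $i\alpha\wedge\bar\alpha\wedge i\alpha'\wedge\bar\alpha'\wedge\omega^{n-2}$ is $c_n\vert\alpha\wedge\alpha'\vert^2$ times the volume form, with $c_n>0$. Unfolding the sum therefore gives
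\begin{equation}\label{eq:unfold}
q(\tau,\Theta)=c_n\Vert\beta^\xi\wedge\alpha\Vert^2 \ .
\end{equation}
Moreover, $\langle\sigma(g)A,\sigma(g')A\rangle=\vert\langle\pi(g)\xi,\pi(g')\xi\rangle\vert^2\geq0$. So every term in the expansion of $q(\tau,\tau)$ is non-negative, and
\begin{equation}\label{eq:pos}
q(\tau,\tau)\geq0 \ .
\end{equation}

Since the Laplacian on sections with coefficients in $\sigma$ is invertible, there is a section $u$ with $\Vert du\Vert\leq C\Vert\tau\Vert$ for which $\tau_0=\tau-i\partial\db u$ is pointwise primitive. The Hodge--Riemann relations, Stokes's theorem and~\eqref{eq:pos} give
$$
c\Vert\tau_0\Vert^2\leq-q(\tau_0,\tau_0)=-q(\tau,\tau)+2q(\tau,i\partial\db u)\leq C\Vert d\tau\Vert\,\Vert\tau\Vert \ .
$$
As $\Theta$ is closed, $q(\tau,\Theta)=q(\tau_0,\Theta)\leq C\Vert\tau_0\Vert$. The claim follows from~\eqref{eq:tau} and~\eqref{eq:unfold}.
\end{proof}

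\section{The main results}\label{s:main}

\subsection{Decay of the heat trace}

The following estimate is the core of the paper.

\begin{thm}\label{t:heat}
If the form $\beta$ in Lemma~\ref{l:F} does not have rank one, then $Z(t)\leq t^{-c\log t}$ for all large $t$.
\end{thm}
\begin{proof}
Write $Z=Z(t)$ and $\ell=1+\log(Z(t/2)/Z(t))$. We shall prove that
\begin{equation}\label{eq:goal}
\ell\geq c\log t
\end{equation}
for large $t$. The theorem follows by applying this to $t,t/2,t/4,\ldots$, down to $\sqrt t$. All constants below are independent of $t$.

We may assume that $\ell\leq\sqrt t$, since otherwise~\eqref{eq:goal} holds. We may also assume that $N(\lambda)>0$ for all $\lambda>0$, since otherwise $Z$ decays exponentially. Then $Z\geq e^{-\varepsilon t}$ for every $\varepsilon>0$ and large $t$. Integrating the inequality $x^k\leq C_k(\ell^k+e^{x-\ell})$, with $x=t\lambda/2$, against $e^{-t\lambda}dN(\lambda)$, we find that on $(1,0)$-forms
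\begin{equation}\label{eq:moments}
\Tr(\Box^kP_t)\leq C_k\,(\ell/t)^k\,Z \ .
\end{equation}

\smallskip\noindent
\emph{Step 1: a sum rule.}
Let $e_j$ be exterior multiplication by $\beta_j$. At a point where the $\beta_j$ are not all proportional, $\sum_je_j^*e_j$ is positive definite on $(1,0)$-covectors. Such points exist by assumption. So Lemma~\ref{l:uc} and~\eqref{eq:moments} show that, for large $t$,
\begin{equation}\label{eq:lower}
\Tr\sum_je_j^*e_jP_t\geq cZ \ .
\end{equation}

On $(1,0)$-forms consider the first order operators $J_j=e_j^*\partial$ and $L_j=e_j\partial^*$. Since $F_j$ is real, $[\partial,F_j]=e_j$ and $[\partial^*,F_j]=-e_j^*$, so
\begin{equation}\label{eq:comm}
[\Box,F_j]=J_j^*-J_j+L_j-L_j^* \ .
\end{equation}
Each of the families $J,J^*,L,L^*$ is covariant, in the sense that it defines a $G$-equivariant operator from forms to $H$-valued forms. For covariant families of differential operators we use the Duhamel inner product of statistical mechanics,
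$$
(A,A')=\int_0^t\Tr\sum_jA_j^*P_sA_j'P_{t-s}\,ds \ .
$$
For $A=A'$ the integrand is the integral over $M\times D$ of the squared norm of the kernel of $P_{s/2}AP_{(t-s)/2}$. This norm is invariant under the diagonal action of $G$, so one may equally integrate over $D\times M$. Hence the inner product is positive semi-definite, and replacing $s$ by $t-s$ shows that $(A,A)=(A^*,A^*)$.

The kernel of $[P_t,F_j]$ is $P_t(x,y)(F_j(y)-F_j(x))$. On the diagonal, the kernel of $J_j[P_t,F_j]$ therefore equals that of $-e_j^*e_jP_t$. On the other hand, since $F$ has bounded derivatives, Duhamel's formula gives
$$
[P_t,F_j]=-\int_0^tP_s[\Box,F_j]P_{t-s}\,ds \ .
$$
Together with~\eqref{eq:lower}, \eqref{eq:comm} and the Cauchy--Schwarz inequality, this yields
\begin{equation}\label{eq:sum}
cZ\leq(J^*,J^*-J+L-L^*)\leq2(J,J)+2(J,J)^{1/2}(L,L)^{1/2} \ .
\end{equation}

\smallskip\noindent
\emph{Step 2: spectral measures.}
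Let $\Pi$ be the projection onto the closure of the image of $\partial$ in the $(2,0)$-forms. Then
$$
J_jP_sJ_j^*=e_j^*\,\Pi\,\Box P_s\,e_j \ , \qquad L_jP_sL_j^*=e_j\,\Box P_s\,e_j^* \ ,
$$
where $\Box P_s$ acts on $(2,0)$-forms in the first formula and on functions in the second. There are positive measures $m$ and $m_0$ on $[0,\infty)^2$ with
\begin{align*}
\int\psi(\lambda)\psi'(\mu)\,dm&=\Tr\sum_je_j^*\,\Pi\,\psi'(\Box)\,e_j\,\psi(\Box) \ ,\\
\int\psi(\lambda)\psi'(\mu)\,dm_0&=\Tr\sum_je_j\,\psi'(\Box)\,e_j^*\,\psi(\Box) \ .
\end{align*}
They are joint spectral measures for composition with $\Box$ on the right and on the left. Since $\beta$ is bounded, the $\lambda$-marginals of both are at most $C\,dN$. The same holds for the $\mu$-marginal of $m$, because $\Box$ on the image of $\Pi$ is unitarily equivalent to a restriction of $\Box$ on $(1,0)$-forms. The $\mu$-marginal of $m_0$ is at most a multiple of the spectral density on functions, which is supported in some $[\delta,\infty)$ with $\delta>0$, as $G$ is not amenable.

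We have
$$
(L,L)=\int\int_0^t\mu\,e^{-s\mu-(t-s)\lambda}\,ds\,dm_0 \ .
$$
The inner integral is at most $2e^{-t\lambda}$ if $\mu\geq2\lambda$, and at most $t\mu e^{-t\mu/2}$ otherwise. Hence $(L,L)\leq CZ+Ce^{-\delta t/4}\leq CZ$. Now~\eqref{eq:sum} implies
\begin{equation}\label{eq:J}
cZ\leq(J,J)=\int_0^tv(s)\,ds \ , \qquad\text{where}\quad v(s)=\int\mu\,e^{-s\mu-(t-s)\lambda}\,dm \ .
\end{equation}
The function $v$ is log-convex, by H\"older's inequality. We bound it at $0$, $t$ and $t/2$.

\smallskip\noindent
\emph{Step 3: the endpoints.}
The bound on the $\mu$-marginal gives $v(t)\leq C\Tr(\Box P_t)$. Since the $\beta_j$ are holomorphic,
$$
\sum_j\langle\Box e_j\alpha,e_j\alpha\rangle=\sum_j\Vert\beta_j\wedge\db\alpha\Vert^2\leq C\langle\Box\alpha,\alpha\rangle \ ,
$$
so that $v(0)\leq C\Tr(\Box P_t)$ as well. By~\eqref{eq:moments},
\begin{equation}\label{eq:ends}
v(0),\ v(t)\leq C(\ell/t)Z \ .
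\end{equation}

\smallskip\noindent
\emph{Step 4: the midpoint.}
Let $R=\sum_je_jP_{t/2}e_j^*$, an equivariant operator on $(2,0)$-forms. Then
\begin{equation}\label{eq:mid}
v(t/2)=\Tr(\Pi\,\Box P_{t/2}\,R)\leq\Vert\Pi\,\Box P_{t/2}\Vert_2\,\Vert R\Vert_2\leq C(\ell/t)Z^{1/2}\Vert R\Vert_2 \ .
\end{equation}
Fix $y\in D$ and an orthonormal basis $u_1,\ldots,u_n$ of the $(1,0)$-covectors at $y$. Write $\beta(y)=\sum_a\xi_a\otimes u_a$, with $\xi_a\in H_\C$, and let $\alpha_a=P_{t/2}(\,\cdot\,,y)u_a$. The kernel of $R$ is given by
$$
R(\,\cdot\,,y)(u_a\wedge u_b)=\beta^{\xi_a}\wedge\alpha_b-\beta^{\xi_b}\wedge\alpha_a \ .
$$
The $\xi_a$ are bounded independently of $y$. We apply Proposition~\ref{p:hodge} to each term and integrate over $y$. By H\"older's inequality and~\eqref{eq:moments},
\begin{align*}
\Vert R\Vert_2^2&\leq C\Big(\int_D\sum_a\Vert\alpha_a\Vert_*^2\,dy\Big)^{3/4}\Big(\int_D\sum_a\Vert d\alpha_a\Vert^2\,dy\Big)^{1/4}\\
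&\leq C\,\big(\Tr(1+\Box)^{n+1}P_t\big)^{3/4}\,\big(\Tr\Box P_t\big)^{1/4}\leq C(\ell/t)^{1/4}Z \ .
\end{align*}
Since $\ell\leq\sqrt t$, inequality~\eqref{eq:mid} becomes $v(t/2)\leq C(\ell/t)Z\,t^{-1/16}$.

\smallskip
Combining this with~\eqref{eq:ends} and log-convexity, we obtain
$$
v(s)\leq C\,\frac{\ell}{t}\,Z\,\exp\Big(-\frac{\min(s,t-s)}{8t}\log t\Big) \ .
$$
Thus $\int_0^tv\leq C\ell Z/\log t$, and comparison with~\eqref{eq:J} proves~\eqref{eq:goal}.
\end{proof}

\subsection{Proofs of Theorems~\ref{t:main} and~\ref{t:SB}}

\begin{proof}[Proof of Theorem~\ref{t:SB}]
Since $a(G)<\infty$, zero is in the spectrum of $\Delta_1$, and Lemma~\ref{l:F} applies. By Lemma~\ref{l:compare} and Theorem~\ref{t:heat}, the form $\beta$ has rank one. Proposition~\ref{p:rankone} gives a pencil with amenable fiber group $K$. Then $G/K$ is not amenable, and so $K$ is virtually nilpotent by Proposition~\ref{p:fiber} and Lemma~\ref{l:compare}.
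\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
If $a(\Gamma)<\infty$, apply Theorem~\ref{t:SB} with $G=\Gamma$.

Conversely, suppose we have~\eqref{eq:ext} with $K$ virtually nilpotent. The group $Q=\pi_1^{orb}(\Sigma)$ is not amenable, so it acts properly and cocompactly on the unit disc. We give it the generators coming from those of $\Gamma$, and denote word lengths by $\vert\cdot\vert$. The function $u(q)=\operatorname{Re}(q\cdot0)$ has no limit at infinity, and the $\ell^2$-norm of $du$ outside the ball of radius $r$ decays exponentially in $r$. The Laplacian $\Delta_0$ on $\ell^2Q$ is invertible, and the Neumann series shows that its inverse preserves exponential decay. Thus $\eta=du-d\Delta_0^{-1}d^*du$ is a non-zero closed and coclosed cochain whose $\ell^2$-norm outside the ball of radius $r$ is at most $Ce^{-cr}$. Its pullback to $\Gamma$ is again closed and coclosed.

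Write elements of $\Gamma$ as $k\,s(q)$, where $k\in K$ and $s(q)$ is a lift of $q$ of length $\vert q\vert$. For $\vert q\vert\leq r+C$, right multiplication by a generator multiplies $k$ on the right by an element of $K$ which has length $O(r)$ in $\Gamma$. By Dehn's algorithm in $Q$, this element has length at most $A^r$ in $K$, for some constant $A>1$. Put $\rho=(2A)^r$, and multiply the pullback of $\eta$ by the function which equals $\max(0,1-\vert k\vert_K/\rho)$ for $\vert q\vert\leq r$ and vanishes otherwise. Since the growth of $K$ is polynomial and doubling, the resulting cochain $\eta_r$ is supported on at most $e^{Cr}$ edges and satisfies
$$
\langle\Delta_1\eta_r,\eta_r\rangle\leq\lambda_r\Vert\eta_r\Vert^2 \ , \qquad \lambda_r=Ce^{-cr} \ .
$$
The spectral projection $E$ of $\Delta_1$ for $[0,2\lambda_r]$ has $\langle E\eta_r,\eta_r\rangle\geq\frac12\Vert\eta_r\Vert^2$. So the sum of its diagonal entries over the support of $\eta_r$ is at least $\frac12$. Each entry is at most $N_\Gamma(2\lambda_r)$. Hence $N_\Gamma(2\lambda_r)\geq\frac12e^{-Cr}$, and $a(\Gamma)<\infty$.
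\end{proof}

\subsection{Harmonic functions and spectral gaps}

\begin{proof}[Proof of Corollary~\ref{c:gap}]
By Theorem~\ref{t:main} we have $a(\Gamma)=\infty$, so $\Tr e^{-t\Delta_1}$ decays faster than every power of $t$.

Let $u$ be a harmonic function, so that $\Delta_1du=0$. Let $\delta_e$ be the indicator cochain of an edge $e$, and $\varepsilon=\Vert\Delta_1\Vert^{-1}$. Then $du(e)=\langle du,(1-\varepsilon\Delta_1)^k\delta_e\rangle$ for all $k$, and the second cochain is supported in a ball $B(Ck)$. Therefore
$$
\vert du(e)\vert^2\leq\Vert du\Vert^2_{B(Ck)}\,\Tr e^{-2\varepsilon k\Delta_1} \ .
$$
If the energy grows polynomially, the right-hand side tends to zero. This proves the first claim.

Rapid decay means that a function $f$ supported in $B(r)$ acts on $\ell^2\Gamma$ with norm at most $Cr^C\Vert f\Vert_{\ell^2}$. The same bound then holds in every tempered representation $\pi$. By duality, the $\ell^2$-norms on balls of the matrix coefficients of $\pi$ grow polynomially. Since $\pi$ has no almost invariant vectors, every class in $H^1(\Gamma;\pi)$ is represented by a harmonic cocycle $b$. The functions $g\mapsto\langle b(g),\xi\rangle$ are harmonic, and their differentials are matrix coefficients. By the first claim they are constant, so $b=0$. Lemma~\ref{l:F} now shows that $\Delta_1$ is invertible, and this is equivalent to the claim about one-forms~\cite[Ch.~2]{Lueck}.
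\end{proof}

\begin{rem}
We have not determined whether the second part of Corollary~\ref{c:gap} holds without rapid decay. In that generality one has to exclude the extensions~\eqref{eq:ext} with arbitrary amenable $K$. Our method also leaves amenable K\"ahler groups aside, because Proposition~\ref{p:hodge} uses the spectral gap on sections.
\end{rem}

\section{Target groups with few relations}\label{s:few}

The main case of Theorem~\ref{t:few} is that of free-by-cyclic groups. We do not compute $a(G)$ for them. Instead we show that, if $a(G)$ is infinite, then $G$ has cohomology after a twist by a non-unitary character. We then extend to Hilbert coefficients Simpson's treatment of such characters.

\begin{prop}\label{p:fbc}
Let $G=\F_r\rtimes\Z$ with $r\geq2$. For every surjection $\pi_1(X)\longrightarrow G$ there is a pencil whose fiber group is trivial or infinite cyclic.
\end{prop}
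\begin{proof}
An amenable normal subgroup of $G$ meets $\F_r$ trivially, and so embeds in $\Z$. It therefore suffices to find a pencil with amenable fiber group. By Theorem~\ref{t:SB} we may assume $a(G)=\infty$.

Let $\chi\colon G\longrightarrow\Z$ be the projection. As $\F_r$ is not amenable, $\mathcal H=H^1(\F_r;\ell^2G)$ is Hausdorff. It is a Hilbert $G$-module of dimension $r-1>0$, on which the generator of $\Z$ induces an invertible equivariant operator $T$. The $\ell^2$-cochain complex of the mapping torus is homotopy equivalent to $1-T\colon\mathcal H\longrightarrow\mathcal H$, placed in degrees one and two. So $a(G)=\infty$ implies that $1-T$ is injective and that $\vert1-T\vert^{-1}$ has finite trace. By the Weyl inequality for Brown measures, in the form proved by Haagerup and Schultz~\cite[Section~2]{HS}, the Brown measure $\mu_T$ of $T$ satisfies
$$
\int\vert1-z\vert^{-1}\,d\mu_T(z)\leq C\Tr\vert1-T\vert^{-1}<\infty \ .
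$$
For $\vert\zeta\vert=1$, multiplication by $\zeta^\chi$ on $\ell^2G$ induces a trace-preserving automorphism of the algebra of equivariant operators on $\mathcal H$, which takes $T$ to $\zeta^{\pm1}T$. Hence $\mu_T$ and the spectrum of $T$ are invariant under rotations. The integral above diverges for the uniform measure on the unit circle, and $\mu_T$ is supported in the spectrum. So the spectrum has a boundary point $z>0$ with $z\neq1$. This is an approximate eigenvalue of $T$, and thus an eigenvalue on $H^1(\F_r;\pi)$, where $\pi$ is an ultrapower of $\ell^2G$. Consequently $H^1(G;\pi\otimes z^{\pm\chi})\neq0$ for the appropriate sign.

Pulling back to $X$, we obtain a non-zero first cohomology class for the connection $d+\theta$ on the flat Hilbert bundle defined by $\pi$. Here $\theta=\theta'+\theta''$ is a non-zero real harmonic one-form, decomposed by type. The corresponding Laplacian on sections is $\Delta+\vert\theta\vert^2$, which is invertible, so the class has a harmonic representative $\eta\neq0$. By Simpson's K\"ahler identities~\cite[Section~2]{S1}, which are local formulas and apply componentwise, $\eta$ is annihilated by $\db+\theta'$ and by $\partial+\theta''$. In particular,
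$$
\theta'\wedge\eta^{1,0}=0 \ , \qquad \theta''\wedge\eta^{0,1}=0 \ .
$$
So $\eta=h'\theta'+h''\theta''$ away from the zeros of $\theta'$. Contracting the equation $d\eta+\theta\wedge\eta=0$ with vectors in the kernel of $\theta'$ shows that $h'$ and $h''$ are parallel along the leaves of $\theta'$. Thus the fundamental group of a smooth leaf through a point where $\eta\neq0$ fixes a non-zero vector of $\pi$. Its image in $G$ is amenable.

We now apply Simpson's Lefschetz theorem~\cite{S2}; see~\cite{Del,Py} for the K\"ahler case. It says that either $\theta'$ is pulled back by a pencil, or the level sets of its primitive on the maximal free Abelian covering of $X$ are connected, and their fundamental groups surject onto that of the covering. In the second case $[G,G]$ would be amenable, which is false. In the first case the general leaves are the fibers of the pencil, and its fiber group is amenable.
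\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:few}]
If $\ltb(G)>0$, then Theorem~\ref{t:SB} gives a pencil with virtually nilpotent fiber group, and this normal subgroup must be finite~\cite[Thm.~7.2]{Lueck}. If $\ltb(G)=0$, then by Hillman's theorem~\cite{Hill} the group $G$ has an aspherical presentation of deficiency one. So it has cohomological dimension at most two and Euler characteristic zero.

Choose a surjection $\chi\colon G\longrightarrow\Z$. If the induced homomorphism $\pi_1(X)\longrightarrow\Z$ has finitely generated kernel, then $\ker\chi$ is finitely generated. Otherwise this homomorphism factors through a pencil, by a theorem of Napier and Ramachandran~\cite{NR}, see also~\cite{Del}. The fiber group $K$ of that pencil lies in $\ker\chi$. If $K$ is cyclic, we are done, so assume that it is not.

By a theorem of Bieri~\cite{Bieri}, a non-trivial finitely presented normal subgroup of infinite index in a finitely generated group of cohomological dimension two is free, and the quotient is virtually free. By coherence this applies to $K$. Multiplicativity of the Euler characteristic shows that $G/K$ is virtually cyclic, and so $K$ has finite index in $\ker\chi$.

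In all remaining cases, therefore, $\ker\chi$ is finitely generated. By coherence and Bieri's theorem it is free, and its rank is at least two because $G$ is not amenable. Proposition~\ref{p:fbc} completes the proof.
\end{proof}

\end{document}
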